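\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\epsilon}

\begin{document}

\title{Smooth isometric embeddings near the Janet dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s_n=n(n+1)/2$. We prove that every smooth Riemannian $n$-manifold has local smooth isometric embeddings into $\R^{s_n+1}$, as conjectured by Gromov.

With one more dimension we obtain a global theorem: every smooth metric on the $n$-torus, on the closed $n$-ball, or on any compact connected parallelizable $n$-manifold with nonempty boundary is induced by a smooth embedding into $\R^{s_n+2}$.
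\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Janet--Cartan theorem realizes a real analytic Riemannian $n$-manifold locally in the Euclidean space of dimension $s_n=n(n+1)/2$, the number of components of the metric. In this paper we show that for smooth metrics one more dimension is enough. On tori and on compact parallelizable manifolds with boundary, two more dimensions are enough even globally.

The smooth theory, beginning with Nash \cite{N2}, rests on {\it free} maps, whose first and second derivatives are linearly independent. Such maps need at least $s_n+n$ dimensions. Greene \cite{Gre} and Gromov and Rokhlin \cite{GR} obtained local embeddings in that dimension. Globally, Gromov \cite{Gr1} reached $s_n+2n+3$. G\"unther \cite{Gu} reached $\max(s_n+2n,\,s_n+n+5)$, and $s_n+n+5$ whenever a free embedding exists in the latter dimension. Below the free range there are results for surfaces \cite{Po,Gr1}, for three-manifolds under curvature assumptions \cite{BGY}, and on perturbations of generic non-free maps \cite{Gr1,DL}. Gromov conjectured that $s_n+1$ dimensions suffice for the local smooth problem, and asked how close to $s_n$ one can come globally, see \cite{Gr1,Gr2}. To our knowledge, the previous bounds valid for all smooth metrics exceed $s_n$ by a quantity of order $n$, already for balls and tori.

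We only require the map to be free along one family of hypersurfaces. The linearized equation can then be solved to any order for errors that oscillate rapidly across these hypersurfaces. Slowly varying errors are absorbed by the quadratic term of a small oscillation. This gives an exact perturbation theorem, and the local conjecture follows from it. For the global statement one has to pass from one family of hypersurfaces to another without changing the metric. This is where the second extra dimension is used.

Several ingredients come from earlier work. The condition on hypersurfaces is that of Janet and Cartan \cite{Ja,Ca}. The circular twist and the iteration with smoothing are Nash's \cite{N1,N2}. The absorption of errors into amplitudes is due to K\"all\'en \cite{Ka}, and repeated integration in the fast variable was used for $C^{1,\alpha}$ immersions in \cite{CHI}. The use of oscillations to make second derivatives independent goes back to \cite{Gr1,Gu}.

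\section{Around the Janet--Cartan theorem}

\subsection{Smooth and analytic embeddings}
Throughout, $n\ge2$ and smooth means $C^\infty$. Our main results are the following.

\begin{thm}\label{thm:local}
Every point of a smooth Riemannian $n$-manifold has a neighborhood that admits a smooth isometric embedding into $\R^{s_n+1}$.
\end{thm}

\begin{thm}\label{thm:global}
Let $V$ be the $n$-torus, or a compact connected parallelizable $n$-manifold with nonempty boundary. Then every smooth Riemannian metric on $V$ is induced by a smooth embedding $V\to\R^{s_n+2}$.
\end{thm}

Compare these with the classical statement. We use its second half, and only for the flat metric.

\begin{thm}[\cite{Ja,Ca}, see {\cite[Chapter 1]{HH}}]\label{thm:JC}
A real analytic Riemannian $n$-manifold has local analytic isometric embeddings into $\R^{s_n}$, and local free analytic isometric embeddings into $\R^{s_n+n}$.
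\end{thm}

\begin{rem}
a) A generic metric has no local smooth isometric embedding in dimension less than $s_n$, see \cite{GR}. So the two theorems are within one and two dimensions of the best possible.

b) For $n=2$ both statements are known \cite{Po,Gr1}. For $n=3$, Theorem \ref{thm:global} places in $\R^8$ every Riemannian $3$-torus, and every closed orientable Riemannian $3$-manifold with an open ball removed.

c) We do not treat arbitrary closed manifolds, and we do not decide whether $s_n+2$ can be lowered to $s_n+1$ in Theorem \ref{thm:global}.
\end{rem}

\subsection{Regular directions}
From now on $V$ is a compact $n$-manifold, possibly with boundary, equipped with an immersion $x:V\to\T^n=\R^n/2\pi\mathbb Z^n$. The manifolds of Theorem \ref{thm:global} are of this kind, since a compact connected parallelizable manifold with nonempty boundary immerses in $\R^n$ \cite{Hi}. For $u:V\to\R^q$ we write $u_i$, $u_{il}$ for the derivatives in $x$, and $G(u)=(u_i\cdot u_l)$ for the induced metric.

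A {\it direction} is a nonzero constant covector $\xi$ with rational coefficients. When $\xi$ is fixed, we rescale it and change coordinates by an element of $GL(n,\mathbb Z)$ so that $\xi=dx^1$. In derivatives and tensor components the indices $i,l$ then run from $1$ to $n$, and $j,k$ run from $2$ to $n$.

\begin{defn}
A map $u$ is {\it $\xi$-regular} if the $s_n$ vectors $u_i$, $u_{jk}$ ($j\le k$) are linearly independent at every point, and the bundle $E_\xi(u)$ of vectors orthogonal to all of them has a nowhere vanishing section.
\end{defn}

This condition is $C^2$-open. The independence means that the map
$$\A(Y,T)=Y^iu_i+T^{il}u_{il}$$
is injective on $\R^n\oplus\K_\xi$, where $\K_\xi$ is the space of symmetric matrices $T$ with $T\xi=0$. We put $m=\dim\K_\xi=s_n-n$.

For numbers $p_i$ and $t_{jk}=t_{kj}$, let $S(p,t)$ be the unique vector orthogonal to $E_\xi(u)$ such that
$$u_i\cdot S(p,t)=p_i,\qquad u_{jk}\cdot S(p,t)=t_{jk}.$$

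\section{Oscillations in one direction}

In this section $q\ge s_n+1$ and $\xi=dx^1$ is fixed.

\subsection{The fast variable}
Let $\theta\in\R/2\pi\mathbb Z$ and let $\lambda$ be a positive integer. For a function $U(x,\theta)$ set $U^\lambda(x)=U(x,\lambda x^1)$. Differentiation of $U^\lambda$ corresponds to the operators
$$X_1=\partial_1+\lambda\partial_\theta,\qquad X_j=\partial_j .$$
Put $G^\lambda(U)=(X_iU\cdot X_lU)$, so that $G(U^\lambda)=G^\lambda(U)^\lambda$. The mean in $\theta$ is denoted by $\langle\,\cdot\,\rangle$, and $\partial_\theta^{-1}$ is the primitive with zero mean.

For $u=u(x)$ we have $G^\lambda(u+v)=G(u)+Lv+G^\lambda(v)$, where
\begin{equation}\label{eq:L}
(Lv)_{il}=X_ip_l+X_lp_i-2u_{il}\cdot v,\qquad p_i=u_i\cdot v .
\end{equation}

We work with families of data, each member of which carries a number $\mu\ge1$. The notation $f=O(M)$ means that
$$|\partial_x^\alpha\partial_\theta^\beta f|\le C_{\alpha\beta}\,M\mu^{|\alpha|}\quad\text{for all }\alpha,\beta,$$
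with the same constants for all members. Constants and thresholds in a conclusion depend only on the constants in the hypotheses and on the prescribed order $N$.

A family of maps $u$ with unit sections $e$ of $E_\xi(u)$ is {\it uniformly regular} if $u,u_i,u_{jk},e=O(1)$ and the Gram determinant of the vectors $u_i,u_{jk}$ is bounded away from zero. Then $u_{1i}=O(\mu)$, and the coefficients of $S$ are $O(1)$.

\begin{lem}\label{lem:linear}
Let $(u,e)$ be uniformly regular and $\lambda\ge\mu^6$. For each $N$ there are linear operators $R$ and $B$, acting on symmetric tensors $h$ and functions $\zeta$ of zero mean, such that for $h,\zeta=O(M)$
\begin{gather*}
Rh=O(M),\qquad LRh=h+O(M\lambda^{-N}),\\
B\zeta=\lambda^{-1}\big(\zeta e+O(M\mu^2/\lambda)\big),\qquad LB\zeta=O(M\lambda^{-N}).
\end{gather*}
\end{lem}

\begin{proof}
Put $R_0h=S(p,t)$, where
$$p_1=\frac{\partial_\theta^{-1}h_{11}}{2\lambda},\qquad p_j=\frac{\partial_\theta^{-1}h_{1j}}{\lambda},\qquad t_{jk}=\frac{\partial_jp_k+\partial_kp_j-h_{jk}}2 .$$
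By \eqref{eq:L}, the tensor $Hh=h-LR_0h$ has zero mean and
$$(Hh)_{jk}=0,\qquad (Hh)_{1i}=-\partial_1p_i-\partial_ip_1+2u_{1i}\cdot R_0h .$$
In general $R_0h=O(M)$ and $Hh=O(M\mu)$. If all $h_{jk}$ vanish, then $R_0h=O(M\mu/\lambda)$ and $Hh=O(M\mu^2/\lambda)$.

Take $R=R_0(1+H+\dots+H^r)$ with $r$ large. Then $Rh=O(M)$ and $h-LRh=H^{r+1}h$ is as small as required. Moreover $Rh=O(M\mu/\lambda)$ if all $h_{jk}$ vanish. The tensor $L(\zeta e)=(-2\zeta\,u_{il}\cdot e)=O(M\mu)$ has zero mean and no $jk$-components. Hence $B\zeta=\lambda^{-1}\big(\zeta e-RL(\zeta e)\big)$ has the stated properties.
\end{proof}

\subsection{Absorption of small errors}
The next statement adds $a^2\xi^2$ to the metric, together with an arbitrary smaller tensor. The term $P$ will be needed only in Section \ref{sec:twist}.

\begin{prop}\label{prop:absorb}
Let $(u,e)$ be uniformly regular, $\lambda\ge\mu^6$, $0<a\le\lambda^{-5}$, and let $h=O(a^3)$ be a symmetric tensor. Suppose that $P$ assigns to maps $U=u+O(a)$ symmetric tensors $P(U)=O(a^3)$, in such a way that $U-U'=O(M)$ implies $P(U)-P(U')=O(a^3M)$. Then for each $N$ and all large $\lambda$ there is $U=u+O(a)$ with
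$$G^\lambda(U)+P(U)=G(u)+a^2\xi^2+h+O(\lambda^{-N}).$$
\end{prop}

Note that then $\|U^\lambda-u\|_{C^r}\le C_r\,a\lambda^r$ for all $r$.

\begin{proof}
1) {\it The profile.} Put $\varphi_1=-(x^2+\dots+x^n)$ and $\varphi_j=x^j$. For positive functions $\sigma_l(x)$ let
$$\zeta=\sum_{l=1}^n\sqrt{2\sigma_l/l}\,\cos(l\theta+\varphi_l).$$
Derivatives of the amplitudes do not contribute to the following means:
$$\rho_1:=\langle(\partial_\theta\zeta)^2\rangle=\sum_l l\sigma_l,\qquad \rho_j:=\langle\partial_\theta\zeta\,\partial_j\zeta\rangle=\sigma_j-\sigma_1 .$$
The map $\sigma\mapsto\rho$ is a linear isomorphism, and $\rho^0=(1,0,\dots,0)$ corresponds to $\sigma_l=1/s_n$. So we may regard $\zeta$ as a function of $\rho(x)$, for $\rho$ near $\rho^0$.

Let $\rho=O(1)$ and $Q(\rho)=G^\lambda(B\zeta)$. By Lemma \ref{lem:linear},
$$X_1B\zeta=\partial_\theta\zeta\,e+O(\mu^2/\lambda),\qquad X_jB\zeta=\lambda^{-1}\big(\partial_j(\zeta e)+O(\mu^3/\lambda)\big).$$
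Since $e\cdot\partial_je=0$, this gives $Q=O(1)$ and
\begin{equation}\label{eq:Q}
\begin{gathered}
\langle Q_{11}\rangle=\rho_1+O(\mu^2/\lambda),\qquad
\langle Q_{1j}\rangle=\lambda^{-1}\rho_j+O(\mu^3/\lambda^2),\\
\langle Q_{jk}\rangle=O(\mu^2/\lambda^2).
\end{gathered}
\end{equation}
Both $Q$ and the remainders in \eqref{eq:Q} are quadratic in $\zeta$. If $\rho$ changes by $O(M)$, each of them therefore changes by $M$ times its stated bound.

\smallskip
2) {\it The equation.} We look for $U=u+aB\zeta+a^2v$ with $v=O(1)$. As $LB\zeta=O(\lambda^{-N})$, it suffices to solve $Lv=F(\rho,v)+O(\lambda^{-N})$, where $F=\xi^2-Q(\rho)-Z(\rho,v)$ and
$$Z_{il}=a\,(X_iB\zeta\cdot X_lv+X_lB\zeta\cdot X_iv)+a^2X_iv\cdot X_lv+a^{-2}(P(U)-h)_{il}.$$
Since $a\le\lambda^{-5}$, we have $Z=O(\lambda^{-4})$. A change of $(\rho,v)$ by $O(M)$ changes $Z$ by $O(M\lambda^{-4})$.

\smallskip
3) {\it The iteration.} Given $(\rho,v)$, define
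\begin{gather*}
\bar v=S\big(0,-\tfrac12\langle F_{jk}\rangle\big),\qquad D_i=\langle F_{1i}\rangle+2u_{1i}\cdot\bar v,\\
v^+=R(F-\langle F\rangle)+\bar v,\qquad \rho_1^+=\rho_1+D_1,\qquad\rho_j^+=\rho_j+\lambda D_j .
\end{gather*}
Up to $O(\lambda^{-N})$, the tensor $F-Lv^+$ has $1i$-components $D_i$ and no $jk$-components. By \eqref{eq:Q},
$$\bar v=O(\mu^2/\lambda^2),\qquad v^+=O(1),\qquad \rho^+=\rho^0+O(\mu^3/\lambda).$$
In the last relation the leading terms of \eqref{eq:Q} have cancelled $\rho$. Thus any fixed number of iterations starting from $(\rho^0,0)$ is defined for large $\lambda$.

Suppose that $\rho$ changes by $O(M)$ and $v$ by $O(\lambda M)$. The same computation shows that $\rho^+$ changes by $O(M')$, and $v^+$ by $O(M)=O(\lambda M')$, where $M'=M\mu^3/\lambda\le M\lambda^{-1/2}$. After $r$ iterations, consequently,
$$\rho^+-\rho=O(\lambda^{-r/2}),\qquad v^+-v=O(\lambda^{1-r/2}).$$
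Hence $D_i=O(\lambda^{-r/2})$ and $L(v^+-v)=O(\lambda^{2-r/2})$. Taking $r=2N+4$ gives $F-Lv=O(\lambda^{-N})$.
\end{proof}

\begin{rem}
This has a nonholonomic interpretation. Regard $x^1$ as time and $u$ as a path of free immersions of an $(n-1)$-manifold. The equations for the components $g_{1j}$ are then constraints on the velocity. A velocity $\zeta e$ is compatible with them and preserves the metric of the slice to first order. A fast loop of such velocities produces the drift $\langle\partial_\theta\zeta\,\partial_j\zeta\rangle$, just as commutators do in the Chow--Rashevsky theorem. Step 1 says that these drifts fill all the constrained directions.
\end{rem}

\subsection{Exact solutions}

\begin{thm}\label{thm:exact}
Consider a family of data $(u,e,g,\mu)$, where $\mu$ is an integer, $(u,e)$ is uniformly regular, the symmetric tensors $g$ form a bounded set in $C^\infty(V)$, and
$$\|g-G(u)-\mu^{-400}\xi^2\|_{C^0}\le\mu^{-800}.$$
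If $\mu$ is large, there is a smooth map $w$ with $G(w)=g$ and $\|w-u\|_{C^2}\le1/\mu$. For each fixed large $\mu$ these maps $w$ form a bounded set in $C^\infty$.
\end{thm}

\begin{proof}
1) Let $\kappa\ge\mu$ and $K\ge200$ be integers, and put $a=\kappa^{-K}$. We say that a map $w$ has {\it level} $(\kappa,K)$ if $\|w-u\|_{C^2}\le1/\mu$ and
\begin{equation}\label{eq:level}
\|w\|_{C^r}\le\kappa^r\quad(1\le r\le5K),\qquad \|g-G(w)-a^2\xi^2\|_{C^0}\le a^4 .
\end{equation}
For large $\mu$ the map $u$ has level $(\mu,200)$, because $u,u_i=O(1)$.

Put $\lambda=\kappa^{24}$ and $\kappa_+=\lambda^2$, and let $K_+$ be $K$ or $K+1$. We claim that there is a threshold $\kappa^*(K)$ with the following property. If $w$ has level $(\kappa,K)$ and $\kappa\ge\kappa^*(K)$, then there is a map $w_+$ satisfying \eqref{eq:level} for $(\kappa_+,K_+)$ and
\begin{equation}\label{eq:step}
\|w_+-w\|_{C^r}\le\kappa^{-2}\quad(r\le K/50),\qquad\|w_+\|_{C^r}\le C_{r,K}\lambda^r\quad(\text{all }r).
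\end{equation}

2) To prove the claim, apply to $w$ a standard smoothing operator at the scale $\kappa^{-2}$. The resulting map $\tilde w$ satisfies
$$\|\tilde w-w\|_{C^r}\le C\kappa^{2r-5K}\quad(r\le5K),\qquad\|\tilde w\|_{C^{r+1}}\le C_r\kappa^{2r}\quad(\text{all }r).$$
It is $2/\mu$-close to $u$ in $C^2$. Project $e$ to $E_\xi(\tilde w)$ and normalize it. With this section the maps $\tilde w$ form a uniformly regular family, with $\kappa^4$ in the role of $\mu$.

Let $a_+=\kappa_+^{-K_+}$ and $h=g-G(\tilde w)-a^2\xi^2-a_+^2\xi^2$. Then $\|h\|_{C^0}\le Ca^4$ and $\|h\|_{C^r}\le C_r\kappa^{2r}$. By interpolation,
$$\|h\|_{C^r}\le C\|h\|_{C^0}^{3/4}\|h\|_{C^{4r}}^{1/4}\le C_r\,a^3\kappa^{2r},$$
so $h=O(a^3)$. Also $a\le\lambda^{-5}$. Proposition \ref{prop:absorb}, with $P=0$ and $N=8K+9$, gives a map $w_+=U^\lambda$ such that
$$\|g-G(w_+)-a_+^2\xi^2\|_{C^0}\le C\lambda^{-8K-9},\qquad\|w_+-\tilde w\|_{C^r}\le C_{r,K}\,\kappa^{24r-K}.$$
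Since $a_+^4\ge\lambda^{-8K-8}$, both \eqref{eq:level} and \eqref{eq:step} follow for large $\kappa$.

\smallskip
3) Assume $\mu\ge\kappa^*(200)$ and iterate, starting from $u$. Increase $K$ by one whenever $\kappa_+\ge\kappa^*(K+1)$, and keep it otherwise. By \eqref{eq:step} the iterates stay $1/\mu$-close to $u$ in $C^2$, so the process continues indefinitely. Both $\kappa$ and $K$ tend to infinity. Hence the iterates converge in every $C^r$, and the limit induces $g$.

The sequence of levels depends only on $\mu$ and on the constants of the family. For a given $r$, the second estimate in \eqref{eq:step} controls the finitely many steps with $K<50r$, and the first controls the others. This proves the boundedness.
\end{proof}

\subsection{The local theorem}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Theorem \ref{thm:JC}, a neighborhood of the origin in flat $\R^{n-1}$ has a free isometric embedding $f$ into the space of dimension $s_{n-1}+n-1=s_n-1$. On a small closed ball $V$ centered at the origin consider
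$$u(x)=\big(f(x^2,\dots,x^n),\,x^1,\,0\big)\in\R^{s_n+1}.$$
This map is $dx^1$-regular, with $e$ the last basis vector, and $G(u)$ is the Euclidean metric.

Let $g$ be the given metric, in coordinates where $g(0)$ is the identity matrix. Put $A=\operatorname{diag}\big(\sqrt{1+\mu^{-400}},1,\dots,1\big)$ and $g^{\mu,\delta}(x)=A\,g(\delta Ax)\,A$. This is the pullback of $\delta^{-2}g$ under $x\mapsto\delta Ax$. For small $\delta$ and all $\mu$ these metrics form a bounded set in $C^\infty(V)$. As $\delta\to0$ they converge to $G(u)+\mu^{-400}(dx^1)^2$.

Take $\mu$ large and then $\delta$ small. By Theorem \ref{thm:exact}, $g^{\mu,\delta}$ is induced by a smooth map into $\R^{s_n+1}$. After rescaling we get an isometric immersion of a neighborhood of the given point, and it is an embedding on a smaller neighborhood.
\end{proof}

\section{Twists and change of direction}\label{sec:twist}

Now let $q=s_n+2$. For a $\xi$-regular map $u$ the plane bundle $E_\xi(u)$ is oriented, being the complement of a framed subbundle of $V\times\R^q$. Since it has a nowhere vanishing section, it has an orthonormal frame $e',e''$.

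\subsection{A twist with slowly varying error}
Fix $u$ and such a frame. For $w$ close to $u$ in $C^2$, projection and orthonormalization give a frame $e'[w],e''[w]$ of $E_\xi(w)$ which depends smoothly on $x$ and on the $2$-jet of $w$. Put
$$\gamma=\cos\theta\;e'[w]+\sin\theta\;e''[w].$$
By a {\it jet expression} we mean a smooth function of $x$, $\theta$ and a finite jet of $w$, defined when the $2$-jet of $w$ is close to that of $u$.

We treat two cases together:
\begin{itemize}
\item[(a)] $b$ is a positive smooth function on $V$, and $\tau=0$;
\item[(b)] $b=0$, and $\tau$ is a positive constant.
\end{itemize}
The frequency is now denoted by $\Lambda$, and $\e=1/\Lambda$.

\begin{lem}\label{lem:twist}
For each $N$ there is a polynomial in $\e$,
$$W=w+\e(b+\e\tau)\gamma+\cdots,$$
whose coefficients are jet expressions and which satisfies
$$G^\Lambda(W)=G(w)+b^2\xi^2+\E_\Lambda[w]\pmod{\e^{N+1}}.$$
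Here $\E_\Lambda=\e\E_1+\dots+\e^N\E_N$, and the $\E_r$ are jet expressions independent of $\theta$. The omitted terms of $W$ are divisible by $\e^2$ in case {\rm(a)} and by $\e^3$ in case {\rm(b)}.
\end{lem}

\begin{proof}
Start with $W=w+\e(b+\e\tau)\gamma$, and let $\Delta=G^\Lambda(W)-G(w)-b^2\xi^2$. This is a polynomial in $\e$. The vectors $\gamma$ and $\partial_\theta\gamma$ are unit vectors orthogonal to $w_i$ and $w_{jk}$, and $w_j\cdot\partial_k\gamma=-w_{jk}\cdot\gamma=0$. Hence $\Delta_{1i}$ is divisible by $\e^r$ and $\Delta_{jk}$ by $\e^{r+1}$, with $r=1$ in case (a) and $r=2$ in case (b).

Suppose inductively that $\Delta-\langle\Delta\rangle$ has these divisibility properties for some $r$. Let $h_{1i}$ and $h_{jk}$ be its coefficients of $\e^r$ and $\e^{r+1}$ respectively. Add to $W$ the term $\e^{r+1}S(p,t)$, where $S$ is formed with $w$ and
$$p_1=-\tfrac12\partial_\theta^{-1}h_{11},\qquad p_j=-\partial_\theta^{-1}h_{1j},\qquad t_{jk}=\tfrac12(\partial_jp_k+\partial_kp_j+h_{jk}).$$
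Modulo $\e$ we have $X_1W=w_1+b\,\partial_\theta\gamma$ and $X_jW=w_j$. The vector $\partial_\theta S(p,t)$ is orthogonal to $\partial_\theta\gamma$. Therefore, to leading order, $\Delta_{11}$, $\Delta_{1j}$ and $\Delta_{jk}$ change by
$$2\e^r\partial_\theta p_1,\qquad\e^r\partial_\theta p_j,\qquad\e^{r+1}(\partial_jp_k+\partial_kp_j-2t_{jk}).$$
These terms cancel $h$, so $r$ increases by one. When $r>N$, take for $\E_\Lambda$ the terms of $\langle\Delta\rangle$ of degree at most $N$.
\end{proof}

\subsection{Exact twists}
Proposition \ref{prop:absorb} always increases the metric slightly in the direction $\xi$. The following notion provides room for this increase.

\begin{defn}
A smooth map $u$ is {\it $\xi$-flexible} if it is a $C^\infty$-limit of maps $\hat u$ with $G(\hat u)=G(u)-a^2\xi^2$, where the constants $a>0$ tend to zero.
\end{defn}

\begin{prop}\label{prop:twist}
Let $u$ be a $\xi$-regular and $\xi$-flexible embedding, and let $\xi'$ be any direction.

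{\rm(a)} For every positive smooth function $b$ there is a $\xi$-regular and $\xi'$-flexible embedding $u^*$ with $G(u^*)=G(u)+b^2\xi^2$.

{\rm(b)} For all $\tau,\delta>0$ there are a $\xi'$-flexible embedding $u^*$ with $G(u^*)=G(u)$ and a unit section $\nu$ of $E_\xi(u)$ such that
$$\|u^*-u\|_{C^1}<\delta,\qquad|u^*_{il}-u_{il}-\tau\xi_i\xi_l\,\nu|<\delta .$$
\end{prop}

\begin{proof}
Put $g=G(u)+b^2\xi^2$, with $b=0$ in case (b).

1) {\it Compensating the slow error in advance.} Take $N=801$ in Lemma \ref{lem:twist}. Let $d$ bound the orders of all jets occurring in $W$ and $G^\Lambda(W)$. For the approximating maps $\hat u$, with $a\to0$, set
$$\Lambda=\lceil a^{-4}\rceil,\qquad\lambda=\lfloor a^{-1/(d+5)}\rfloor .$$
These maps form a uniformly regular family with $\mu=1$.

Let $P(U)$ be $\E_\Lambda[w]$ with each derivative $\partial^\alpha w$ replaced by $X^\alpha U$, where the operators $X_i$ have frequency $\lambda$. If $U=\hat u+O(a)$, then $X^\alpha(U-\hat u)=O(a\lambda^d)$ for $|\alpha|\le d$, and $a\lambda^d\to0$. Hence $P(U)=O(a^4)$. A change of $U$ by $O(M)$ changes $P(U)$ by $O(a^4\lambda^dM)=O(a^3M)$.

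Apply Proposition \ref{prop:absorb} to $\hat u$, with $h=-\Lambda^{-400}\xi^2$ and a sufficiently high order. Since $\Lambda$ is bounded by a fixed power of $\lambda$, we obtain maps $w=U^\lambda$ with
$$\|G(w)+\E_\Lambda[w]-G(u)+\Lambda^{-400}\xi^2\|_{C^0}\le C\Lambda^{-801}.$$
They satisfy $\|w-\hat u\|_{C^r}\le C_ra\lambda^r$. In particular $w\to u$ in $C^{d+4}$.

\smallskip
2) {\it Twisting.} Let $y=W^\Lambda$, where $W$ is built from $w$ by Lemma \ref{lem:twist}. Then
$$\|g-G(y)-\Lambda^{-400}\xi^2\|_{C^0}\le C\Lambda^{-801}.$$
Write $\gamma_0=\cos\theta\,e'+\sin\theta\,e''$ and evaluate it and its $\theta$-derivative at $\theta=\Lambda x^1$. Uniformly on $V$, as $a\to0$,
\begin{equation}\label{eq:y}
\begin{gathered}
y=u+o(1),\qquad y_1=u_1+b\,\partial_\theta\gamma_0+o(1),\\
y_j=u_j+o(1),\qquad y_{jk}=u_{jk}+o(1).
\end{gathered}
\end{equation}
In case (b) we also have $y_{il}=u_{il}-\tau\xi_i\xi_l\gamma_0+o(1)$.

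By \eqref{eq:y}, the Gram determinant of $y_i,y_{jk}$ is bounded below, and $\gamma_0$ is almost orthogonal to these vectors. Let $e$ be the normalized projection of $\gamma_0$ to $E_\xi(y)$. Each further derivative of $y_i$, $y_{jk}$ or $e$ costs at most a factor $C\Lambda$, because $\lambda\le\Lambda$. So $(y,e)$ is a uniformly regular family with $\mu=\Lambda$.

\smallskip
3) {\it Making it exact.} Apply Theorem \ref{thm:exact} to $y$ and to the tensors $g-\beta\xi'^2$, where $0<\beta\le\Lambda^{-801}$. For a fixed large $\Lambda$ the solutions are bounded in $C^\infty$. A subsequence with $\beta\to0$ therefore converges in $C^\infty$ to a map $u^*$. This map induces $g$, is $\xi'$-flexible, and satisfies $\|u^*-y\|_{C^2}\le1/\Lambda$. For large $\Lambda$ it is $\xi$-regular, and in case (b) it satisfies the required inequalities with $\nu=-\gamma_0$.

Finally, let $\pi$ be the nearest point retraction onto $u(V)$, slightly extended if there is a boundary. The vector $\partial_\theta\gamma_0$ is normal to $u(V)$, so \eqref{eq:y} shows that $\pi\circ u^*\to u$ in $C^1$. Hence $u^*$ is an embedding for large $\Lambda$.
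\end{proof}

\subsection{Change of direction}
A twist of type (b) leaves the metric unchanged and adds a large term of rank one to the second derivatives. We show that $m$ such twists, in directions very close to $\xi$, produce regularity in any prescribed direction.

\begin{prop}\label{prop:change}
Let $u$ be a $\xi$-regular and $\xi$-flexible embedding, and let $\eta$ be any direction. Then $G(u)$ is also induced by an $\eta$-regular and $\eta$-flexible embedding.
\end{prop}

\begin{proof}
We may assume that $\eta$ is not proportional to $\xi$. The square of a covector $z$ is regarded as the linear form $z^2(T)=T(z,z)$ on symmetric matrices.

\smallskip
1) {\it The directions.} Choose covectors $z_1,\dots,z_m$ whose squares restrict to a basis of $\K_\xi^*$. Let $\mathcal F_r\subset\K_\xi$ be the common kernel of $z_1^2,\dots,z_{r-1}^2$. Thus
$$\K_\xi=\mathcal F_1\supset\mathcal F_2\supset\dots\supset\mathcal F_{m+1}=0 .$$
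We claim that there are directions $\xi_1=\xi,\ \xi_2,\dots,\xi_m,\ \xi_{m+1}=\eta$ such that, for every $r\le m+1$:
\begin{itemize}
\item[$(*)$] the forms $\xi_1^2,\dots,\xi_{r-1}^2$ are independent on $\K_{\xi_r}$, and their common kernel $\K_r'\subset\K_{\xi_r}$ is as close to $\mathcal F_r$ as we wish.
\end{itemize}
Indeed, for $r\le m$ try $\xi_r=\xi+\sum_{c<r}\delta^cz_c$. On $\K_{\xi_r}$ we have, for $c<r$,
$$\xi_c^2=(\xi_r-\xi_c)^2=\delta^{2c}\big(z_c+o(1)\big)^2\qquad(\delta\to0).$$
This gives $(*)$ for $r\le m$ when $\delta$ is small, and these conditions are open.

For $r=m+1$, condition $(*)$ is the nonvanishing of a polynomial in $\xi_2,\dots,\xi_m$. The polynomial is not identically zero, since $\xi^2\ne0$ on $\K_\eta$ and squares span $\K_\eta^*$. A small perturbation of $\xi_2,\dots,\xi_m$ makes them rational and satisfies this condition too.

\smallskip
2) {\it The twists.} Put $u^{(0)}=u$. For $r=1,\dots,m$, obtain $u^{(r)}$ from $u^{(r-1)}$ by Proposition \ref{prop:twist}(b) in the direction $\xi_r$. Use $\xi'=\xi_{r+1}$, the same large $\tau$ at each step, and the error $1/\tau$. We have to check that $u^{(r-1)}$ is $\xi_r$-regular for all $r\le m+1$.

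Let $\A_r$ be the map $\A$ of $u^{(r)}$, and let $\nu_r$ be the unit section produced at step $r$. Then
\begin{equation}\label{eq:A}
\big\|\A_{r-1}-\A_0-\tau\textstyle\sum_{c<r}\xi_c^2\,\nu_c\big\|\le C/\tau .
\end{equation}
Put
$$I_r=\A_{r-1}(\R^n\oplus\K_{\xi_r}),\qquad J_r=\A_0(\R^n\oplus\mathcal F_r).$$
The spaces $J_r$ decrease with $r$, and $\A_0$ is uniformly injective on $\R^n\oplus\K_\xi$. Below, ``almost'' refers to errors that become uniformly small if we first make the spaces $\K'_r$ close to $\mathcal F_r$ and then take $\tau$ large.

Assume inductively that $\nu_1,\dots,\nu_{r-1}$ are almost orthonormal and almost orthogonal to $J_r$. By $(*)$ there are $T_c\in\K_{\xi_r}$, $c<r$, dual to the forms $\xi_c^2$, and they span a complement of $\K_r'$. By \eqref{eq:A}, the vector $\tau^{-1}\A_{r-1}(0,T_c)$ is almost $\nu_c$, while on $\R^n\oplus\K_r'$ the map $\A_{r-1}$ is almost $\A_0$. Hence $\A_{r-1}$ is injective on $\R^n\oplus\K_{\xi_r}$, and
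\begin{equation}\label{eq:I}
I_r\ \text{ is almost }\ J_r\oplus\operatorname{span}(\nu_1,\dots,\nu_{r-1}).
\end{equation}

It remains to find a nowhere vanishing section of $I_r^\perp$. For $r=1$ it exists by hypothesis. For $r>1$, rotate $\nu_{r-1}$ by a right angle in the oriented plane $I_{r-1}^\perp$. The resulting unit vector is orthogonal to $\nu_{r-1}$. By \eqref{eq:I} for $r-1$, it is almost orthogonal to $\nu_1,\dots,\nu_{r-2}$ and to $J_{r-1}\supset J_r$. By \eqref{eq:I} for $r$, its projection to $I_r^\perp$ never vanishes. Thus $u^{(r-1)}$ is $\xi_r$-regular.

If $r\le m$, step $r$ can now be performed. The new vector $\nu_r$ is orthogonal to $I_r$. By \eqref{eq:I} it is almost orthogonal to $\nu_1,\dots,\nu_{r-1}$ and to $J_{r+1}$, which completes the induction. The embedding $u^{(m)}$ is the required one.
\end{proof}

\subsection{The global theorem}

\begin{lem}\label{lem:start}
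For every direction $\xi$ there is a $\xi$-regular embedding $V\to\R^{s_n+2}$.
\end{lem}

\begin{proof}
We first construct a $\xi$-regular map of $\T^n$. Choose integer covectors $z_1,\dots,z_m$ whose squares form a basis of $\K_\xi^*$, with dual basis $T_1,\dots,T_m$. Start with the product of circles in $\R^{2n}\subset\R^q$; note that $q>2n$. Its normal bundle is trivial.

Suppose that the vectors $u_i$ and $\A(0,T_c)$, $c<r$, are independent, and that their orthogonal complement has an orthonormal frame $f_1,f_2,\dots$. This frame has at least three elements if $r\le m$. Replace $u$ by
$$u-\tau\lambda^{-2}\big(\cos\theta\,f_1+\sin\theta\,f_2\big),\qquad\theta=\lambda z_r(x).$$
As $\lambda\to\infty$, the listed vectors change by $o(1)$, while $\A(0,T_r)$ gains the term $\tau(\cos\theta\,f_1+\sin\theta\,f_2)+o(1)$. Take $\tau$ large and then $\lambda$ large. The enlarged list is independent, and its complement is framed by the projections of $-\sin\theta\,f_1+\cos\theta\,f_2,\ f_3,\dots$. After $m$ steps the map is $\xi$-regular.

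Compose this map with $x:V\to\T^n$. Since $q>2n$, a generic small perturbation of the composition is an embedding, and it is still $\xi$-regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
1) Let $g$ be the given metric. Rescale the embedding $u^0$ of Lemma \ref{lem:start} so that $g-G(u^0)$ is positive definite. Apply Theorem \ref{thm:exact} to $u^0$ and to the tensors $G(u^0)+(\mu^{-400}-\beta)\xi^2$, where $\mu$ is large and $0<\beta\le\mu^{-801}$. Passing to a convergent subsequence as $\beta\to0$, we get a $\xi$-regular and $\xi$-flexible embedding $u$ for which $g-G(u)$ is still positive definite.

\smallskip
2) The values of $g-G(u)$ form a compact set of positive definite matrices. They therefore lie in the interior of the cone generated by the squares of finitely many directions $\eta_1,\dots,\eta_M$. Near each point, $g-G(u)$ is a combination of these squares with smooth positive coefficients. A partition of unity gives
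$$g-G(u)=b_1^2\eta_1^2+\dots+b_M^2\eta_M^2$$
with smooth positive functions $b_r$ on $V$.

\smallskip
3) For $r=1,\dots,M$ perform two operations. First use Proposition \ref{prop:change} to make the current embedding $\eta_r$-regular and $\eta_r$-flexible without changing its metric. Then add $b_r^2\eta_r^2$ to the metric by Proposition \ref{prop:twist}(a) with $\xi'=\eta_r$. The new embedding is again $\eta_r$-regular and $\eta_r$-flexible, so the process continues. After $M$ rounds we have a smooth embedding into $\R^{s_n+2}$ that induces $g$.
\end{proof}

\end{document}
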